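\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\R{\mathbb{R}}
\def\E{\mathcal{E}}
\def\K{\mathcal{K}}
\def\B{\mathcal{B}}
\def\epsilon{\varepsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\fl}{(-\Delta)^s}
\newtheorem{theo}{\bf Theorem}[section]
\newtheorem{lem}[theo]{\bf Lemma}
\newtheorem{rem}[theo]{\bf Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Nodal domains of fractional eigenfunctions in convex domains: two counterexamples}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent By Courant's theorem, a second Dirichlet eigenfunction of the Laplacian has exactly two nodal domains. We show that this theorem fails for the fractional Laplacian $\fl$, for every $s\in(0,1)$, even in smooth uniformly convex domains. In a first counterexample, valid in every dimension $N\ge2$, the second eigenfunction has at least three nodal domains. In a second one, valid in every dimension $N\ge3$, it has as many as one wishes. The domains are long and thin. The eigenfunction concentrates near their center, and its sign far from the center is dictated by its first two moments.
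\end{abstract}

\section{Introduction and main results}

We study the sign of the solutions of the eigenvalue problem
\be\label{eq}\left\{\begin{array}{rcll}
\fl u&=&\lambda u&\hbox{in }\Omega,\\
u&=&0&\hbox{in }\R^N\setminus\Omega,\end{array}\right.
\ee
where $0<s<1$ and $\Omega\subset\R^N$ is a smooth bounded domain. Domains are connected, and smooth means $C^\infty$. The operator has symbol $|\xi|^{2s}$, that is
$$\fl u(z)=c_0\ {\rm p.v.}\!\int_{\R^N}\frac{u(z)-u(z')}{|z-z'|^{\gamma}}\,dz',\qquad\gamma=N+2s,$$
with $c_0=c_0(N,s)>0$. The eigenvalues $\lambda_1<\lambda_2\le\lambda_3\le\cdots$ are the min-max values of the quadratic form $\E$ of $\fl$ on the functions of $H^s(\R^N)$ vanishing outside $\Omega$. The nodal domains of an eigenfunction $u$ are the connected components of $\{u\neq0\}$.

For the Laplacian, Courant's theorem~\cite{ch} says that an eigenfunction associated with $\lambda_j$ has at most $j$ nodal domains. Does the same bound hold for~(\ref{eq})? Failing that, is there a bound in terms of $j$, $N$ and $s$, at least when $\Omega$ is convex? Courant's proof breaks down, because the restriction of $u$ to a nodal domain does not solve the equation there. The first question goes back at least to the work of Ba\~nuelos and Kulczycki~\cite{bk}, see also the survey~\cite{f}. We answer both questions in the negative.

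Let us recall what is known. Courant's argument does apply to the extension of $u$ to the half-space $\R^{N+1}_+$, see~\cite{bk,cs}. In dimension one, or for radial functions, planar topology turns this into a bound on the number of sign changes of $u$ itself. This is the starting point of the oscillation theory of Frank, Lenzmann and Silvestre~\cite{fl,fls}, on which their uniqueness theorems for nonlinear ground states rest. In a ball, the second eigenfunctions are antisymmetric and have two nodal domains, see~\cite{bbdg,dkk,fftw}. In the opposite direction, Andrews and Chen~\cite{ac} found, for $s=1/2$, a Schr\"odinger operator with a multi-well potential on an interval whose second eigenfunction changes sign twice. We know of no earlier counterexample for~(\ref{eq}) in a convex domain. Our first result is the following.

\begin{theo}\label{th1}
Let $N\ge2$ and $s\in(0,1)$. There is a smooth bounded uniformly convex domain $\Omega\subset\R^N$ in which $\lambda_2$ is simple and the second eigenfunction of~$(\ref{eq})$ has at least three nodal domains.
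\end{theo}

\begin{rem}{\rm The domain is a long ellipsoid of revolution, slightly deformed near its center. The theorem holds for $s$ as close to $1$ as one likes, with a domain depending on $s$. By contrast, for the Laplacian in a convex planar domain, the second nodal line is a single arc joining two boundary points~\cite{a,m}.}
\end{rem}

From dimension three on, no bound of Courant type survives.

\begin{theo}\label{th2}
Let $N\ge3$, $s\in(0,1)$ and $k\ge3$. There is a smooth bounded uniformly convex domain $\Omega\subset\R^N$ in which $\lambda_2$ is simple and the second eigenfunction of~$(\ref{eq})$ has more than $k$ nodal domains.
\end{theo}

\begin{rem}{\rm In the plane, the number of nodal domains of the second eigenfunction is also unbounded among smooth simply connected domains, see Remark~\ref{remplane}. We do not know whether it is bounded among convex planar domains.}
\end{rem}

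The strategy comes from the counterexample of Hamel, Nadirashvili and Sire~\cite{hns} to the convexity of level sets for semilinear equations. They work in a very long convex domain. An energy comparison confines the bump of a constrained minimizer to a small part of it. Elsewhere the solution is governed by the cross-section, and three aligned points give the conclusion. We apply this scheme to the second eigenfunction. The new feature is that the bump acts at a distance, through the kernel $|z-z'|^{-\gamma}$. Seen from far away, it is the sum of a monopole and a dipole. By making it slightly asymmetric, we tune the monopole so that the resulting field is negative exactly in a prescribed ball. It then remains to let the convex domain stick out of this ball in many places.

Thin ellipsoids were recently used by De~Nitti, Fern\'andez-Real, Grube and Prasad~\cite{dfgp} to show that the first eigenfunction of~(\ref{eq}) need not be log-concave. The reduction to a lower-dimensional operator in Step~3 below is classical for the Laplacian, see e.g.~\cite{fs}. The three regimes in~(\ref{eta}) already appear in the gap estimates of Dyda and Kulczycki~\cite{dk} for rectangles.

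We use the following standard facts. Eigenfunctions are bounded, continuous in $\R^N$ and smooth in $\Omega$, so that~(\ref{eq}) holds pointwise~\cite{rs,sv}. The first one is positive. Since the Dirichlet heat kernel is dominated by the heat kernel $K_\theta$ of $\fl$ in $\R^N$, which is bounded, every eigenfunction satisfies
\be\label{heat}
|u|\le e^{\lambda\theta}\,K_\theta*|u|\quad\hbox{for all }\theta>0.
\ee

\section{The second eigenfunction in long convex domains}

Both counterexamples follow from a more general statement, to which this section is devoted. We fix $d\in\{1,2\}$, assume that $n=N-d\ge1$, and write $z=(x,y)\in\R^d\times\R^n$.

\begin{theo}\label{th3}
There is a quadratic form $Q$ on $\R^d$, with $|X|^2\le Q(X)\le2|X|^2$, which has the following property. Let $G\ge0$ be a smooth convex function on $\R^d$ vanishing near $0$, and let $\Sigma=\{Q+G<1\}$. Let $\rho>0$, let $\B\subset\R^d$ be the open ball with center $-\rho e_1$ and radius $\rho$, and let $\K\subset\R^d\setminus\partial\B$ be compact. Then there are $R>0$ and a smooth bounded uniformly convex domain $\Omega$, with
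$$R\Sigma\times\{0\}\subset\Omega\subset R\Sigma\times\R^n,$$
in which $\lambda_2$ is simple and a second eigenfunction $u$ satisfies, for $(x,y)\in\Omega$,
$$u(x,y)<0\ \hbox{ if }x/R\in\K\cap\B,\qquad u(x,y)>0\ \hbox{ if }x/R\in\K\setminus\B.$$
\end{theo}

The proof has five steps. We first study an operator in $\R^d$ which will describe the bump. We then define domains depending on a large parameter $L$ and an asymmetry parameter $t$. Thirdly, we show that the second eigenfunction concentrates at the scale $L$. Next, we choose $t$. Finally, we determine the sign of the eigenfunction at a much larger scale $R$.

We need some notation. The letter $C$ stands for constants independent of $L$ and $t$, and the Fourier transform is unitary. Let $\mu_1<\mu_2$ be the first two eigenvalues of $\fl$ in the unit ball of $\R^n$, and let $\phi\ge0$ be the first eigenfunction, with $\|\phi\|_2=1$. The function $\phi_h(y)=h^{-n/2}\phi(y/h)$ is the first eigenfunction of the ball of radius $h$, with eigenvalue $\mu_1h^{-2s}$. For $L\ge3$ we set
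\be\label{eta}
\alpha=\min(2,n+2s)\in(1,2],\qquad
\eta=\left\{\begin{array}{ll}L^{-2}&\hbox{if }n+2s>2,\\ L^{-2}\log L&\hbox{if }n+2s=2,\\ L^{-n-2s}&\hbox{if }n+2s<2.\end{array}\right.
\ee
In all cases $\eta\ge L^{-2}$ and $\eta\ge L^{-n-2s}$.

For $(\xi,\zeta)\in\R^d\times\R^n$, let $\sigma(\xi,\zeta)=(|\xi|^2+|\zeta|^2)^s-|\zeta|^{2s}$. This is a concave increasing function of $|\xi|^2$ vanishing at $\xi=0$. Hence
\be\label{sigma1}
0\le\sigma(\xi/L,\zeta)\le(1+|\xi|^2)\,\sigma(e_1/L,\zeta),\qquad\sigma(\xi/L,\zeta)\le sL^{-2}|\xi|^2|\zeta|^{2s-2}.
\ee
For each $\xi$ we have, against continuous compactly supported functions,
\be\label{sigma2}
\eta^{-1}\sigma(\xi/L,\zeta)\,d\zeta\ \longrightarrow\ |\xi|^\alpha\,\nu\quad\hbox{as }L\to\infty,
\ee
where $\nu=s|\zeta|^{2s-2}d\zeta$ if $n+2s>2$, and $\nu$ is a positive multiple of $\delta_0$ otherwise. The first case follows from dominated convergence. In the other two, $n=1$, and the mass away from $\zeta=0$ tends to $0$ by~(\ref{sigma1}). Moreover, with $a=|\xi|/L$, the integral $\int_\R\sigma\,d\zeta$ is a positive multiple of $a^{1+2s}$ if $s<1/2$, while $\int_{-1}^1\sigma\,d\zeta=a^2\log(1/a)+O(a^2)$ if $s=1/2$. We put $\kappa=\int|\hat\phi|^2d\nu\in(0,\infty)$.\medskip

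{\it Step 1: a limiting operator in $\R^d$.} Given a positive definite quadratic form $Q$ and a real function $P\in C_c^\infty(\R^d\setminus\{0\})$, consider
$$H_t=\kappa(-\Delta)^{\alpha/2}+s\mu_1(Q+tP)\quad\hbox{in }L^2(\R^d).$$
This operator has compact resolvent, and $C_c^\infty(\R^d)$ is a form core. We call $E_1(t)\le E_2(t)\le\cdots$ its eigenvalues. Observe that the Fourier transform turns $H_0$ into a {\it local} Schr\"odinger operator, with the convex potential $\kappa|\xi|^\alpha$.

\begin{lem}\label{lemlimit}
One can choose $Q$, with $|X|^2\le Q\le2|X|^2$, and $P$ so that $E_2(t)$ is simple for small $|t|$, and its real normalized eigenfunction $\psi_t$, taken continuous in $t$, has the following properties. It is even in $X_2$ if $d=2$. The function $\hat\psi_t$ is continuous, $\hat\psi_0$ is of class $C^1$, and
$$\partial_1\hat\psi_0(0)\neq0,\qquad\lim_{t\to0}\hat\psi_t(0)/t\ \hbox{ exists and is not }0.$$
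\end{lem}

\noindent{\bf Proof.} We first choose $Q$ so that $E_2(0)$ is simple, with an eigenfunction which is odd in $X_1$ and, if $d=2$, even in $X_2$. If $d=1$, we take $Q=X^2$ and apply Sturm--Liouville theory in the variable $\xi$.

If $d=2$, we take $Q=X_1^2+\beta X_2^2$ and start with $\beta=1$. Up to a constant factor, $H_0$ becomes $S=-\Delta+\kappa'|\xi|^\alpha$. Let $\Lambda^*$ be the lowest eigenvalue of $S$ on the functions $g_0(r)\cos\vartheta$, in polar coordinates. Higher angular modes have larger eigenvalues. We claim that the second radial eigenvalue $\Lambda$ is also larger than $\Lambda^*$. The argument is a Darboux transformation, as in~\cite{bgm}.

Let $f_1=e^{-w}$ be the ground state of $S$, with eigenvalue $\Lambda_1$. It is log-concave by the theorem of Brascamp and Lieb~\cite{bl} on convex potentials. It is also radial, hence nonincreasing in $r$. Let $f$ be a radial eigenfunction for $\Lambda$, and let $g=f_1\,\partial_1(f/f_1)=g_0(r)\cos\vartheta$. Differentiating the equation
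$$-\Delta(f/f_1)+2\nabla w\cdot\nabla(f/f_1)=(\Lambda-\Lambda_1)\,f/f_1$$
gives $Sg+2w''(r)g=\Lambda g$. Furthermore, $rf_1g_0=(\Lambda-\Lambda_1)\int_r^\infty ff_1\,r'dr'$. Since $f_1$ is nonincreasing and $f$ decays exponentially, $g\in L^2$. Testing the equation for $g$ against $\chi^2g$, with radial cut-offs $\chi$ increasing to $1$, we obtain
$$\Lambda^*\!\int g^2+2\int w''g^2\le\Lambda\int g^2.$$
Here $w''\ge0$ is not identically zero, and the zeros of $g_0$ in $(0,\infty)$ are isolated. The claim follows.

Thus, for $\beta=1$, we have $E_1<E_2=E_3<E_4$, and the second eigenspace of $H_0$ is spanned by two normalized functions $X_1f_*(|X|)$ and $X_2f_*(|X|)$. They lie in different parity classes. The derivatives in $\beta$ of the two corresponding eigenvalues are $s\mu_1\int X_1^2X_2^2f_*^2$ and $s\mu_1\int X_2^4f_*^2$, and the latter is three times the former. So any $\beta>1$ close to $1$ is suitable.

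In both cases, $\hat\psi_0$ is a multiple of the Dirichlet ground state of a Schr\"odinger operator in $\{\xi_1>0\}$. Hopf's lemma gives $\partial_1\hat\psi_0(0)\ne0$. Since $\hat\psi_0$ decays exponentially, $\psi_0$ is real analytic, and thus nonzero almost everywhere.

We now choose $P$. As $d\le2$, local elliptic regularity shows that functions in the domain of $H_0$ have continuous Fourier transforms, and that $f\mapsto\hat f(0)$ is continuous for the graph norm. Let $L^2_e$ be the space of $L^2$ functions which are even in each variable. The number $E_2(0)$ is not in the spectrum of $H_0$ restricted to $L^2_e$. For $E$ close to $E_2(0)$, the formula
$$\ell_E(f)=\big[(H_0-E)^{-1}f\big]^{\wedge}(0)$$
therefore defines a nonzero bounded linear form on $L^2_e$, depending continuously on $E$. Let $P$ range over the functions of $C_c^\infty(\R^d\setminus\{0\})$ which are odd in $X_1$ and, if $d=2$, even in $X_2$. Since $\psi_0\ne0$ a.e., the products $P\psi_0$ are dense in $L^2_e$. We fix such a $P$ with $\ell_{E_2(0)}(P\psi_0)\ne0$.

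For small $|t|$, the eigenvalue $E_2(t)$ stays simple and $\psi_t$ stays even in $X_2$. The even and odd parts of $\psi_t$ with respect to $X_1$ satisfy $(H_0-E_2(t))\psi_t^e=-s\mu_1tP\psi_t^o$. Consequently,
$$\hat\psi_t(0)/t=-s\mu_1\,\ell_{E_2(t)}(P\psi_t^o)\ \longrightarrow\ -s\mu_1\,\ell_{E_2(0)}(P\psi_0)\ne0.\eqno\Box$$

{\it Step 2: construction of the convex domains.} From now on, $Q$ and $P$ are those of Lemma~\ref{lemlimit}, and $G$, $\rho$, $\K$ are as in Theorem~\ref{th3}. Let $t_0>0$ be so small that, for $|t|\le t_0$, the eigenvalue $E_2(t)$ is simple and $D^2(Q+tP)\ge I$. We set $R=L/\sqrt\eta$ and
$$\Omega_{L,t}=\big\{(x,y);\ |y|^2+Q(x/R)+G(x/R)+t\eta P(x/L)<1\big\}.$$
These domains are smooth, bounded and uniformly convex, and $1\ll L\ll R$ as $L\to\infty$. For large $L$ they satisfy $R\Sigma\times\{0\}\subset\Omega_{L,t}\subset R\Sigma\times\R^n$. The section of $\Omega_{L,t}$ above $x=LX$ is the ball of radius $h(X)=(1-\eta W(X))_+^{1/2}$, where
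\be\label{W}
W(X)=Q(X)+tP(X)+\eta^{-1}G(\sqrt\eta X)\ge|X|^2/2.
\ee
On any fixed compact set, $W=Q+tP$ for large $L$.

To a function $u$ vanishing outside $\Omega_{L,t}$ we associate $U(X,y)=L^du(LX,y)$. Writing $\E_n$ for the form of $\fl$ in $\R^n$, we have by Plancherel's formula
$$\frac{\E(u)-\mu_1\|u\|_2^2}{\eta\,\|u\|_2^2}=\frac{V_L(U)+T_L(U)}{\|U\|_2^2},$$
where
$$V_L(U)=\frac1\eta\int\big[\E_n(U(X,\cdot))-\mu_1\|U(X,\cdot)\|_2^2\big]dX,\qquad T_L(U)=\frac1\eta\iint\sigma(\xi/L,\zeta)|\hat U|^2d\xi\,d\zeta.$$
Let $a(X)=\int U(X,y)\phi_{h(X)}(y)\,dy$, with $\phi_0=0$. Since $h^{-2s}\ge1+s\eta W$, the spectral decomposition in each section gives
\be\label{lower}
V_L(U)\ge s\mu_1\iint WU^2+\frac{\mu_2-\mu_1}{\eta}\,\|U-a\phi_h\|_2^2.
\ee

{\it Step 3: concentration of the second eigenfunction at the scale $L$.} Eigenfunctions of $\Omega_{L,t}$ will always be normalized by $\|U\|_2=1$.

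\begin{lem}\label{lemconv}
Let $L\to\infty$ and $t\to t^*\in[-t_0,t_0]$ along a sequence. Then
$$\eta^{-1}\big(\lambda_j(\Omega_{L,t})-\mu_1\big)\to E_j(t^*)\quad\hbox{for }j=1,2,3.$$
For a suitable choice of sign, the second eigenfunctions satisfy $U\to\psi_{t^*}(X)\phi(y)$ in $L^2(\R^N)$.
\end{lem}

\noindent{\bf Proof.} Let $\mathcal H$ be the quadratic form of $H_{t^*}$. We begin with compactness and a lower bound. Consider any functions $U$ as in Step~2 with $\|U\|_2=1$ and $V_L(U)+T_L(U)\le C$. By~(\ref{W}) and~(\ref{lower}), $\int|X|^2a^2\le C$ and $\|U-a\phi_h\|_2\to0$. Since $h\to1$ locally uniformly, it follows that $\|U-a\phi\|_2\to0$. This difference is supported in $\{|y|\le1\}$, so that
$$\epsilon_L(\xi):=\sup_\zeta|\hat U(\xi,\zeta)-\hat a(\xi)\hat\phi(\zeta)|\ \longrightarrow\ 0\quad\hbox{in }L^2(\R^d).$$
As $\hat\phi$ is positive on $\{|\zeta|\le1\}$, we have $|\hat a(\xi)|^2\le C|\hat U(\xi,\zeta)|^2+C\epsilon_L(\xi)^2$ there. For $A>0$, we multiply this by $\eta^{-1}\sigma(Ae_1/L,\zeta)$ and integrate over $\{|\xi|>A,\,|\zeta|\le1\}$. The monotonicity of $\sigma$ and~(\ref{sigma2}) give
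$$\limsup\int_{|\xi|>A}|\hat a|^2\le CA^{-\alpha}.$$
Hence the functions $a$ are relatively compact in $L^2(\R^d)$. Along a subsequence, $U\to\psi\phi$ in $L^2$ for some $\psi$, and $\hat U(\xi,\cdot)\to\hat\psi(\xi)\hat\phi$ uniformly for a.e. $\xi$. Fatou's lemma,~(\ref{sigma2}) and~(\ref{lower}) then yield
\be\label{liminf}
\mathcal H(\psi)\le\liminf\,\big(V_L(U)+T_L(U)\big).
\ee

We turn to the upper bound. For $\psi\in C_c^\infty(\R^d)$, take $U=\psi\phi_h$. Then $\|U\|_2=\|\psi\|_2$ for large $L$, and $V_L(U)\to s\mu_1\int(Q+t^*P)\psi^2$. By~(\ref{sigma1}),~(\ref{sigma2}) and dominated convergence, $T_L(\psi\phi)\to\kappa\int|\xi|^\alpha|\hat\psi|^2$. It remains to estimate $T_L(Z)$ for $Z=\psi(\phi_h-\phi)$. For a function $f$ of $y$, put
$$[f]^2=\frac1\eta\int\sigma(e_1/L,\zeta)|\hat f|^2d\zeta\le C\sup_{|\zeta|\le1}|\hat f|^2+C\int_{|\zeta|\ge1}|\zeta|^{2s-2}|\hat f|^2d\zeta.$$
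Since $\hat\phi_h(\zeta)=h^{n/2}\hat\phi(h\zeta)$ and $y_i\phi\in H^s(\R^n)$, we have $[\partial_h\phi_h]\le C$ for $h\in[1/2,1]$. On the support of $\psi$, $|h-1|+|\nabla_Xh|\le C\eta$. So~(\ref{sigma1}) gives
$$T_L(Z)\le\int\big([Z(X,\cdot)]^2+[\nabla_XZ(X,\cdot)]^2\big)dX\le C\eta^2.$$
Therefore $V_L(U)+T_L(U)\to\mathcal H(\psi)$.

The map $\psi\mapsto U$ being linear, the min-max principle shows that the upper limit of $\eta^{-1}(\lambda_j-\mu_1)$ is at most $E_j(t^*)$. Along a subsequence, the first three eigenfunctions thus converge to orthonormal functions $\psi^j\phi$. Applying~(\ref{liminf}) to their linear combinations gives the convergence of the eigenvalues, and also $\mathcal H(\psi^j)\le E_j(t^*)$. Since $E_1<E_2<E_3$, the function $\psi^1$ is the ground state of $H_{t^*}$ and $\psi^2=\pm\psi_{t^*}$.\hfill$\Box$\medskip

In particular, for large $L$ and all $|t|\le t_0$, the eigenvalue $\lambda=\lambda_2(\Omega_{L,t})$ is simple and $|\lambda-\mu_1|\le C\eta$. In the rest of this section, $u$ is the corresponding eigenfunction. We need more decay than the energy provides.

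\begin{lem}\label{lemmoment}
For large $L$ and $|t|\le t_0$, we have $\iint(1+|X|^2)\,|U|\,dX\,dy\le C$.
\end{lem}

\noindent{\bf Proof.} Write $\langle X\rangle=(1+|X|^2)^{1/2}$, $q=2+d/2$ and $\chi(X)=\langle X\rangle^q$. Let $\omega(X)=\|U(X,\cdot)\|_2$ and $\mathcal N=\|\langle X\rangle\chi\omega\|_2$, which is finite since the domain is bounded. With $\tilde\chi(x)=\chi(x/L)$, testing~(\ref{eq}) against $\tilde\chi^2u$ gives
$$\E(\tilde\chi u)-\lambda\|\tilde\chi u\|_2^2=\frac{c_0}2\iint\frac{(\tilde\chi(x)-\tilde\chi(x'))^2}{|z-z'|^\gamma}\,u(z)u(z')\,dz\,dz'.$$
We bound the left side from below by~(\ref{W}) and~(\ref{lower}). On the right side we apply Schur's test in $y,y'$, using
$$\int_{|y'|<1}|z-z'|^{-\gamma}dy'\le C\min\big(|x-x'|^{-d-2s},|x-x'|^{-\gamma}\big).$$
After rescaling, this gives
\be\label{agmon}
\mathcal N^2\le C\|\chi\omega\|_2^2+C\iint_{|X'|\le|X|}(\chi(X)-\chi(X'))^2J(X-X')\,\omega(X)\omega(X')\,dX\,dX',
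\ee
where $J(X)=\eta^{-1}L^d\min(|LX|^{-d-2s},|LX|^{-\gamma})$. By~(\ref{eta}), $J(X)\le|X|^{-\gamma}$ and
$$\int_{|X|\le1}|X|^2J\,dX\le\frac{C}{\eta L^2}\Big(1+\int_1^Lr^{1-n-2s}dr\Big)\le C.$$

Where $|X-X'|\le\langle X\rangle/2$, we have $(\chi(X)-\chi(X'))^2\le C\min(1,|X-X'|^2)\chi(X)\chi(X')$. This region thus contributes at most $C\|\chi\omega\|_2^2$ to~(\ref{agmon}). The other region contributes at most
$$C\|\omega\|_1\int\langle X\rangle^{2q-\gamma}\omega\,dX\le C\|\chi\omega\|_2\,\mathcal N,$$
by the Cauchy--Schwarz inequality, because $2q>d$ and $2q-2\gamma-2<-d$. Since $\|\omega\|_2=1$, H\"older's inequality gives $\|\chi\omega\|_2\le\mathcal N^{q/(q+1)}$. So $\mathcal N\le C$. Finally, $\int\langle X\rangle^2\omega\le C\mathcal N$ because $2-2q<-d$.\hfill$\Box$\medskip

{\it Step 4: choice of the asymmetry parameter.} Consider the moments
$$m=\int u\,dz=\iint U,\qquad p=\int x\,u\,dz=L\iint X\,U\ \in\R^d.$$

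\begin{lem}\label{lemtune}
For all large $L$, one can choose $t\in(-t_0,t_0)$ and the sign of $u$ so that
\be\label{tuned}
L/C\le p_1\le CL,\qquad p=p_1e_1+o(L),\qquad m=\frac{\gamma}{2\rho}\,\frac{p_1}{R}.
\ee
\end{lem}

\noindent{\bf Proof.} By Lemmas~\ref{lemconv} and~\ref{lemmoment}, $\int(1+|X|^2)|\psi_t|\le C$ for $|t|\le t_0$. Hence $\int X_1\psi_t$ is continuous in $t$, and $\int\psi_t=(2\pi)^{d/2}\hat\psi_t(0)$. By Lemma~\ref{lemlimit}, after decreasing $t_0$ and possibly changing the sign of all $\psi_t$, we may assume that $\int X_1\psi_t>0$ on $[-t_0,t_0]$, and that $\int\psi_{t_0}$ and $\int\psi_{-t_0}$ are nonzero with opposite signs. If $d=2$, then $\int X_2\psi_t=0$.

Lemmas~\ref{lemconv} and~\ref{lemmoment} also show that $p_1\ne0$ for large $L$. We fix the sign of $u$ by requiring $p_1>0$. Then, uniformly in $|t|\le t_0$,
$$m\to\int\phi\int\psi_t,\qquad\frac pL\to\Big(\int\phi\int X_1\psi_t\Big)e_1\qquad\hbox{as }L\to\infty.$$
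This gives the first two properties in~(\ref{tuned}), for every $t$. Since $L/R\to0$, the quantity $m-\gamma p_1/(2\rho R)$ has opposite signs at $t=\pm t_0$ for large $L$.

It remains to see that this quantity is continuous in $t$ for fixed $L$. Given $\epsilon>0$, convexity gives $(1-\epsilon)\Omega_{L,t}\subset\Omega_{L,t'}\subset(1+\epsilon)\Omega_{L,t}$ for $t'$ close to $t$. So $\lambda_2$ is continuous in $t$, by scaling and domain monotonicity. As $t'\to t$, the eigenfunctions are bounded in $H^s$, and any $L^2$ limit is a normalized second eigenfunction of $\Omega_{L,t}$ with $p_1\ge0$. By simplicity, this limit is $u$. The intermediate value theorem concludes the proof.\hfill$\Box$\medskip

{\it Step 5: the sign of the eigenfunction at the scale $R$.} We fix $t$ as in Lemma~\ref{lemtune}, and we write $\Omega=\Omega_{L,t}$ and $\tau=p_1R^{-\gamma-1}$. Let $0<r<r'<1$ be fixed, and let $v=u\,{\bf 1}_{\{|x|\ge rR\}}$. Constants may now depend on such radii. At the points of $\Omega$ with $|x|\ge r'R$,
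\be\label{eqv}
\fl v-\lambda v=F(z):=c_0\int_{|x'|<rR}\frac{u(z')}{|z-z'|^\gamma}\,dz'.
\ee
For such $z$ and all $z'\in\Omega$, we have
$$\Big|\frac{{\bf 1}_{\{|x'|<rR\}}}{|z-z'|^\gamma}-\frac1{|x|^\gamma}-\gamma\,\frac{x\cdot x'}{|x|^{\gamma+2}}\Big|\le C\,\frac{1+|x'|^2}{R^{\gamma+2}}.$$
This is Taylor's formula if $|x'|<rR$, and it is obvious otherwise. By Lemma~\ref{lemmoment}, $\int(1+|x'|^2)|u|\le CL^2$, and $L^2R^{-\gamma-2}=o(\tau)$. Hence~(\ref{tuned}) yields, uniformly in $\Omega\cap\{|x|\ge r'R\}$,
\be\label{field}
F(z)=c_0\tau\big(F_\infty(x/R)+o(1)\big),\qquad F_\infty(\bar x)=\frac{\gamma}{2\rho}\,\frac{|\bar x+\rho e_1|^2-\rho^2}{|\bar x|^{\gamma+2}}.
\ee
The function $F_\infty$ is negative in $\B$ and positive outside $\overline\B$. We shall transfer these signs to $u$, up to the boundary of $\Omega$, by means of barriers built on the cross-section.

By~(\ref{W}), we have $|y|\le h_0:=(1-r^2/2)^{1/2}$ in $\Omega\cap\{|x|\ge rR\}$. Fix $h_1\in(h_0,1)$, and let $\Phi(y)$ be a multiple of $\phi_{h_1}$ such that $\Phi\ge1$ for $|y|\le h_0$. We view $\Phi$ as a function on $\R^N$. Since $\lambda\to\mu_1<\mu_1h_1^{-2s}$, there is $\delta>0$ such that, for large $L$,
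\be\label{Phi}
\fl\Phi-\lambda\Phi\ge\delta\quad\hbox{for }|y|\le h_0.
\ee
Let now $\chi:\R^d\to[0,1]$ be any fixed smooth function which is constant outside a compact set. Then
\be\label{Psi}
\Psi(z)=\chi(x/R)\Phi(y)\quad\hbox{satisfies}\quad\fl\Psi-\lambda\Psi\ge-CR^{-2s}\quad\hbox{for }|y|\le h_0.
\ee
Indeed, $\fl\Psi-\chi(x/R)\fl\Phi$ is the principal value of
$$c_0\int\big(\chi(x/R)-\chi(x'/R)\big)\,\Phi(y')\,|z-z'|^{-\gamma}dz'.$$
After symmetrizing under $x'\mapsto2x-x'$ and integrating in $y'$, this is bounded in absolute value by $C\int_{\R^d}\min(1,|\bar x|^2/R^2)\,|\bar x|^{-d-2s}d\bar x=CR^{-2s}$.

\begin{lem}\label{lemmp}
Let $D$ be an open subset of $\Omega\cap\{|x|>r'R\}$. Let $w$ be bounded in $\R^N$, continuous in $\overline D$ and smooth in $D$. If $w\ge0$ outside $D$ and $\fl w-\lambda w>0$ in $D$, then $w>0$ in $D$.
\end{lem}

\noindent{\bf Proof.} Otherwise the minimum of $w/\Phi$ over $\overline D$ is a number $-\epsilon\le0$, attained at a point of $D$. The function $w+\epsilon\Phi$ is nonnegative in $\R^N$ and vanishes at that point. There, $(\fl-\lambda)(w+\epsilon\Phi)\le0$, which contradicts the assumption and~(\ref{Phi}).\hfill$\Box$\medskip

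We first use this lemma to bound $M(r)=\sup_{|x|\ge rR}|u|$. Let $r<r'<r''<1$. Take $\chi=1$ in $\{|\bar x|\le r'\}$, $\chi=0$ in $\{|\bar x|\ge r''\}$, and $D=\Omega\cap\{|x|>r'R\}$. By~(\ref{eqv})--(\ref{Psi}), Lemma~\ref{lemmp} applies to
$$w=\pm v+M(r)\Psi+C'\big(\tau+R^{-2s}M(r)\big)\Phi$$
when $C'$ is a large constant. Thus
$$M(r'')\le C\big(\tau+R^{-2s}M(r)\big)\quad\hbox{whenever }0<r<r''<1.$$
On the other hand, $\|u\|_\infty\le C\|u\|_1\le C$ by~(\ref{heat}) and Lemma~\ref{lemmoment}, while $\tau\ge R^{-\gamma-1}$ for large $L$. Iterating the last inequality a fixed number of times, larger than $(\gamma+1)/(2s)$, we get
\be\label{tail}
M(r)\le C\tau\quad\hbox{for each fixed }r\in(0,1).
\ee

Finally, let $\K^+=\K\setminus\B$. This is a compact set disjoint from $\overline\B$. Let $O$ be a bounded open neighborhood of $\K^+$ whose closure does not meet $\overline\B$. Since $0\in\partial\B$, we can choose $0<r<r'<1$ such that $\overline O\subset\{|\bar x|>r'\}$. Take $\chi=0$ on $\K^+$ and $\chi=1$ outside $O$, and set
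$$D=\Omega\cap\{x/R\in O\},\qquad w=v+M(r)\Psi.$$
Then $w\ge0$ outside $D$. In $D$, formulas~(\ref{eqv}),~(\ref{field}),~(\ref{Psi}) and~(\ref{tail}) give
$$\fl w-\lambda w\ge\tau\Big(c_0\min_{\overline O}F_\infty-o(1)-CR^{-2s}\Big)>0$$
for large $L$. By Lemma~\ref{lemmp}, $u=w>0$ at all points of $\Omega$ with $x/R\in\K^+$. The same argument applies to $-u$ and the compact set $\K\cap\B$, with $\overline O\subset\B$. This proves Theorem~\ref{th3}.\hfill$\Box$

\section{Counterexamples: proofs of Theorems~\ref{th1} and~\ref{th2}}

\noindent{\bf Proof of Theorem~\ref{th1}.} We apply Theorem~\ref{th3} with $d=1$, for which $Q=X^2$. Take $G=0$ and $\rho=1/4$, so that $\Sigma=(-1,1)$ and $\B=(-1/2,0)$, and take $\K=\{-3/4,-1/4,1/2\}$. Consider the three aligned points $(-3R/4,0)$, $(-R/4,0)$ and $(R/2,0)$ of $\Omega$. The eigenfunction is positive at the first and at the third. It is negative on the whole section $\Omega\cap\{x=-R/4\}$, which contains the second point and separates the other two. The three points therefore belong to different nodal domains.\hfill$\Box$\medskip

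\noindent{\bf Proof of Theorem~\ref{th2}.} We now take $d=2$ and $\rho=1/10$. Fix radii such that
$$\rho_1\cos(\pi/k)<\rho_3<\rho<\rho_2<\rho_1.$$
For $i=1,2$, let $\Pi_i$ be the closed regular $k$-gon with center $o=-\rho e_1$, circumradius $\rho_i$, and one vertex on the positive $X_1$-axis. The origin is an interior point of $\Pi_2$. Since $\rho_1<2\rho$, we have $Q<1$ in $\Pi_1$. The vertices $a_1,\dots,a_k$ of $\Pi_2$ lie outside $\overline\B$.

Write $\Pi_2=\bigcap_i\{l_i\le0\}$ with affine functions $l_i$. Let $g$ be a smooth convex function on $\R$ which vanishes exactly on $(-\infty,0]$, and let $G=\sum_ig(l_i)$. Multiplying $g$ by a large constant, we may assume that $G\ge1$ outside $\Pi_1$. Then $\Pi_2\subset\Sigma\subset\Pi_1$. We apply Theorem~\ref{th3} with
$$\K=\overline{B(o,\rho_3)}\cup\{a_1,\dots,a_k\}.$$
The eigenfunction is positive at the $k$ points $(Ra_i,0)\in\Omega$, and negative at all points of $\Omega$ with $x/R\in\overline{B(o,\rho_3)}$. Hence the map $(x,y)\mapsto x/R$ sends $\{u>0\}$ into $\Pi_1\setminus\overline{B(o,\rho_3)}$. As $\rho_3$ exceeds the inradius of $\Pi_1$, this set meets none of the $k$ rays from $o$ through the midpoints of the sides. So the points $a_i$ lie in different components of it. It follows that $u$ has at least $k$ positive nodal domains, besides a negative one.\hfill$\Box$

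\begin{rem}\label{remplane}{\rm Without convexity, the conclusion of Theorem~\ref{th2} also holds in the plane, in smooth simply connected domains. Let $\Omega_0$ be the ellipse $\Omega_{L,0}$, with $N=2$, $d=1$, $G=0$ and $L$ large. Its second eigenvalue is simple, so the eigenfunction $u_0$ is even or odd in $x$. Since $p_1\ne0$, it is odd, and $m=0$. The function
$$F_0(z)=c_0\int u_0(z')\,|z-z'|^{-\gamma}dz'$$
therefore takes both signs outside $\overline{\Omega_0}$, as its expansion for $z=(x,0)$ and $x\to\pm\infty$ shows. Choose a smooth simple arc $\Gamma$ which starts on $\partial\Omega_0$, then stays outside $\overline{\Omega_0}$, and passes successively through points $z_0,\dots,z_k$ at which $F_0$ has alternating signs. Let $\Omega_\epsilon$ be a smooth simply connected domain containing $\Omega_0\cup\Gamma$ and contained in its $\epsilon$-neighborhood.

As $\epsilon\to0$, the eigenvalues of $\Omega_\epsilon$ converge to those of $\Omega_0$, by domain monotonicity and the local compactness of $H^s$ in $L^2$. Thus $\lambda_2(\Omega_\epsilon)$ is simple, and suitably normalized second eigenfunctions $u_\epsilon$ converge to $u_0$ in $L^1$. By~(\ref{heat}) they are uniformly bounded. By~(\ref{heat}) again, with $\theta$ small, they tend to $0$ locally uniformly outside $\overline{\Omega_0}$.

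Fix a small disc $B=B(z_i,3r)$, and suppose for instance that $F_0>0$ on $\overline B$. Let $\chi\ge0$ be smooth, equal to $0$ in $B(z_i,r)$ and to $1$ outside $B(z_i,2r)$. The function $w=u_\epsilon{\bf 1}_B+\chi\sup_B|u_\epsilon|$ is nonnegative outside $D=\Omega_\epsilon\cap B(z_i,2r)$, and $\fl w=F_0+o(1)>0$ in $D$. By the maximum principle, $u_\epsilon>0$ in $\Omega_\epsilon\cap B(z_i,r)$. For small $\epsilon$, each of these discs cuts the tube around $\Gamma$. Hence $z_0,\dots,z_k$ belong to different nodal domains.}
\end{rem}

\begin{thebibliography}{99}
\small
\bibitem{a} G. Alessandrini, Nodal lines of eigenfunctions of the fixed membrane problem in general convex domains, {\it Comment. Math. Helv.} 69 (1994).
\bibitem{ac} B. Andrews, S. Chen, Counterexample to the second eigenfunction having one zero for a non-local Schr\"odinger operator, preprint (2025).
\bibitem{bk} R. Ba\~nuelos, T. Kulczycki, The Cauchy process and the Steklov problem, {\it J. Funct. Anal.} 211 (2004).
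\bibitem{bgm} B. Baumgartner, H. Grosse, A. Martin, The Laplacian of the potential and the order of energy levels, {\it Phys. Lett. B} 146 (1984).
\bibitem{bbdg} J. Benedikt, V. Bobkov, R. N. Dhara, P. Girg, Nonradiality of second eigenfunctions of the fractional Laplacian in a ball, {\it Proc. Amer. Math. Soc.} 150 (2022).
\bibitem{bl} H. J. Brascamp, E. H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation, {\it J. Funct. Anal.} 22 (1976).
\bibitem{cs} L. Caffarelli, L. Silvestre, An extension problem related to the fractional Laplacian, {\it Comm. Partial Differential Equations} 32 (2007).
\bibitem{ch} R. Courant, D. Hilbert, {\it Methods of Mathematical Physics}, Vol. I, Interscience, 1953.
\bibitem{dfgp} N. De Nitti, X. Fern\'andez-Real, F. Grube, H. Prasad, Superharmonicity of the fractional ground state, arXiv:2608.11686.
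\bibitem{dk} B. Dyda, T. Kulczycki, Spectral gap for stable process on convex planar double symmetric domains, {\it Potential Anal.} 27 (2007).
\bibitem{dkk} B. Dyda, A. Kuznetsov, M. Kwa\'snicki, Eigenvalues of the fractional Laplace operator in the unit ball, {\it J. London Math. Soc.} 95 (2017).
\bibitem{fftw} M. M. Fall, P. A. Feulefack, R. Y. Temgoua, T. Weth, Morse index versus radial symmetry for fractional Dirichlet problems, {\it Adv. Math.} 384 (2021).
\bibitem{f} R. L. Frank, Eigenvalue bounds for the fractional Laplacian: a review, in {\it Recent Developments in Nonlocal Theory}, De Gruyter, 2018.
\bibitem{fl} R. L. Frank, E. Lenzmann, Uniqueness of non-linear ground states for fractional Laplacians in $\R$, {\it Acta Math.} 210 (2013).
\bibitem{fls} R. L. Frank, E. Lenzmann, L. Silvestre, Uniqueness of radial solutions for the fractional Laplacian, {\it Comm. Pure Appl. Math.} 69 (2016).
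\bibitem{fs} L. Friedlander, M. Solomyak, On the spectrum of the Dirichlet Laplacian in a narrow strip, {\it Israel J. Math.} 170 (2009).
\bibitem{hns} F. Hamel, N. Nadirashvili, Y. Sire, Convexity of level sets for elliptic problems in convex domains or convex rings: two counterexamples, {\it Amer. J. Math.} 138 (2016).
\bibitem{m} A. D. Melas, On the nodal line of the second eigenfunction of the Laplacian in $\R^2$, {\it J. Differential Geom.} 35 (1992).
\bibitem{rs} X. Ros-Oton, J. Serra, The Dirichlet problem for the fractional Laplacian: regularity up to the boundary, {\it J. Math. Pures Appl.} 101 (2014).
\bibitem{sv} R. Servadei, E. Valdinoci, A Brezis--Nirenberg result for non-local critical equations in low dimension, {\it Commun. Pure Appl. Anal.} 12 (2013).
\end{thebibliography}

\end{document}
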